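\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Orthospectrum identities for hyperbolic 3--manifolds\\
and the derivative of the boundary map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for a geodesic link in a closed hyperbolic 3--manifold, the derivative of the complex lengths of the components with respect to the holonomies of the meridians is an explicit series over the orthogeodesics of the link. This is the first of an infinite sequence of identities, each of which evaluates a series over the orthospectrum in terms of an algebraic linking number. We prove the corresponding identities for cusps, the first of which gives the quartic terms of the Neumann--Zagier potential. As a consequence, the first order boundary behaviour of the $SL_N(\C)$--character varieties of a cusped manifold, for all $N$ together, determines the manifold up to finite ambiguity.
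\end{abstract}

\section{Introduction}

Let $L=\alpha_1\cup\dots\cup\alpha_n$ be an oriented geodesic link in a closed oriented hyperbolic 3--manifold $M$. If $M\setminus L$ is triangulated by positively oriented ideal tetrahedra, then Choi~\cite{Ch} shows that the holonomies of the meridians are local coordinates on the deformation variety, as are those of the longitudes. Casella, Luo and Tillmann~\cite{CLT} extend this property of the \emph{boundary map} to vertex links of any genus. The derivative of the longitudes with respect to the meridians describes how $L$ responds to a change of cone angles, and it is defined whether or not a triangulation exists. Hodgson and Kerckhoff~\cite{HK} estimate this response in terms of the tube radius. We determine it exactly.

Let $\lambda_a$ be the complex length of $\alpha_a$, and let $\delta$ run over the complex lengths of the set $\cO(a,b)$ of orthogeodesics from $\alpha_a$ to $\alpha_b$. We show that for every $j\ge1$,
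\begin{equation}\label{eq:closed}
\one_{a=b}\,\lambda_a+2\sum_{\cO(a,b)}Q_j(\cosh\delta)=2\pi i\,\Lk_j(a,b)
\end{equation}
(Theorem~\ref{thm:closed}). Here $Q_j$ is the Legendre function of the second kind, and $\Lk_j(a,b)$ is a linking number with coefficients in the $(2j+1)$--dimensional irreducible representation of $PSL_2(\C)$. It is an algebraic number, and the matrix $\Lk_1$ is the derivative in question. For the geodesics running from a cusp $a$ to a cusp $b$ of a manifold of finite volume, we show that $\pi i\sum e^{-(j+1)\delta}$ lies in the invariant trace field for every $j\ge1$, and that
\begin{equation}\label{eq:quartic}
\frac{\partial\tau_a}{\partial(u_b^2)}(0)=-\frac{\pi i}{6}\sum_{\cO(a,b)}e^{-2\delta},
\end{equation}
where $\tau_a(u)$ is the cusp shape function of Neumann and Zagier (Theorem~\ref{thm:cusped}). All series converge absolutely if $j\ge2$, and in order of increasing length if $j=1$.

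The identities can be inverted. The algebraic numbers occurring in them determine the orthospectrum and the volume, and hence the manifold up to finitely many possibilities (Corollary~\ref{cor:recover}). For a cusped manifold these numbers record the derivative of the restriction of the $SL_N(\C)$--character varieties to the boundary. By contrast, infinitely many manifolds can share the entire boundary curve of their geometric $PSL_2(\C)$--component \cite[\S4]{CLT}. The case $j=1$ also gives an inequality for the orthospectrum of any link that carries a positively oriented triangulation (Corollary~\ref{cor:positive}).

Our identities are in the tradition of Basmajian~\cite{Ba}, McShane~\cite{Mc} and Luo and Tan~\cite{LT}; the orthospectrum of a closed geodesic was studied by Meyerhoff~\cite{Me}. The left-hand side of \eqref{eq:closed} for $j=1$ has the same form as Riera's formula~\cite{Ri} for the Weil--Petersson pairing of length gradients on a surface. The proof averages a three-dimensional version of the forms used in relative Poincar\'e series (see Katok~\cite{Ka}). For cusps this is Harder's construction of Eisenstein cohomology, and for congruence groups rationality of the resulting constant terms is due to him~\cite{Ha}. Untwisted linking numbers of geodesics are related to Poincar\'e series by Dang and Rivi\`ere~\cite{DR}, in unit tangent bundles of surfaces, and to theta series by Christensen~\cite{Chr}, in arithmetic 3--manifolds. Corollary~\ref{cor:recover} is a counterpart of the results of Menal-Ferrer and Porti~\cite{MP3} on higher torsions and the length spectrum. We use no arithmeticity. The main difficulty is the case $j=1$, where the series lie at the critical exponent; we treat it by equidistribution and a Tauberian argument.

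The paper ends with examples. The first is the shortest geodesic of Vol3, which Futer, Purcell and Schleimer~\cite{FPS} show to carry no positively oriented triangulation. It lies exactly on the boundary of our inequality. We do not settle the conjecture, stated in \cite{FPS}, that no geodesic in Vol3 carries one. The others are the figure-eight knot and manifolds with isolated cusps.

\section{Preliminaries}

Throughout, $G=PSL_2(\C)$ acts on $\HH^3=\{(w,h)\in\C\times\R_{>0}\}$, and $M=\Gamma\backslash\HH^3$ is an oriented hyperbolic 3--manifold of finite volume with invariant trace field $K$. This is a number field~\cite{MR}.

\subsection{Conventions for vector fields}

For $j\ge1$, let $V_j$ be the space of polynomials $p(X)$ of degree at most $2j$. We regard these as sections $p(X)\,\partial_X^{\,j}$ of the $j$--th power of the tangent bundle of the Riemann sphere, so that $G$ acts by push-forward. The invariant symmetric bilinear form $B$ on $V_j$ is normalised by $B(X^j,X^j)=1$. Then $B(X^j,p)$ is the coefficient of $X^j$ in $p$, and
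$$
B(e_z,p)=p(z),\qquad\text{where}\qquad e_z=(-1)^j\binom{2j}{j}^{-1}(X-z)^{2j}.
$$

The space $V_1$ is the Lie algebra of $G$, and $\exp(q)$ is the time-one map of the field $q$. The elements of trace zero in the invariant quaternion algebra of $\Gamma$ form a $\Gamma$--invariant $K$--form of this Lie algebra, on which $B$ takes values in $K$. Their $j$--fold products span a $\Gamma$--invariant $K$--form of $V_j$.

A non-zero field $q\in V_1$ is \emph{axial} if $B(q,q)=1$ and \emph{parabolic} if $B(q,q)=0$. Each class is a single $G$--orbit. An axial field generates unit speed translation along an oriented geodesic, its \emph{axis}. We define a function $r_q$ and a map $\pi_q$ to the sphere at infinity by $G$--equivariance and the formulae
\begin{equation}\label{eq:models}
\begin{aligned}
q&=X:&\qquad \sinh r_q&=|w|/h,&\qquad \pi_q&=\frac{w}{|w|}\sqrt{|w|^2+h^2};\\
q&=1:& r_q&=-\log h,& \pi_q&=w.
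\end{aligned}
\end{equation}
So $r_q$ is the distance to the axis or a Busemann function, and $\pi_q$ follows its gradient to infinity. The map $\pi_q$ is not defined on the axis.

\subsection{Geodesic links}\label{sec:links}

Suppose that $M$ is closed and that $L=\alpha_1\cup\dots\cup\alpha_n$ is a union of disjoint oriented simple closed geodesics. Let $q_a$ be the axial field of a lift of $\alpha_a$. On a thin tube about $\alpha_a$ choose a meridian $m_a$ and a longitude $l_a$ parallel to $\alpha_a$. In coordinates where $q_a=X$, we orient $m_a$ so that $\arg w$ increases. The imaginary part of the complex length $\lambda_a$ is taken to be the change in $\arg w$ along $l_a$.

Let $\cO(a,b)$ be the set of oriented geodesic arcs of positive length from $\alpha_a$ to $\alpha_b$ that are orthogonal to $L$ at both ends. These correspond to the orbits of the stabiliser of $q_b$ in $\Gamma$ on $\Gamma q_a\setminus\{q_b\}$, and this action is free. The arc corresponding to $q$ has \emph{complex length} $\delta\in\C/2\pi i\mathbb{Z}$ given by $\cosh\delta=B(q,q_b)$ and $\re\delta>0$. We always write $d=\re\delta$; this is the length of the arc.

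Raghunathan's theorem gives $H^1(M;V_j)=0$ (see \cite{Ra,MP1}). By duality, $H_1(M;V_j)=H_2(M;V_j)=0$, and hence
$$
H_1(M\setminus L;V_j)\cong H_2(M,M\setminus L;V_j)\cong\bigoplus_a H_0(\alpha_a;V_j).
$$
The coinvariants $H_0(\alpha_a;V_j)$ are one-dimensional and spanned by $q_a^j$. So the cycles $m_a\otimes q_a^j$ form a basis, and we define the \emph{linking numbers} by
\begin{equation}\label{eq:link}
[\,l_b\otimes q_b^j\,]=\sum_a\Lk_j(a,b)\,[\,m_a\otimes q_a^j\,].
\end{equation}

Let $\rho_t$ be a smooth path of representations of $\pi_1(M\setminus L)$ starting at the holonomy of $M$. For small $t$ we have $\rho_t(l_a)=\exp(\lambda_a(t)q_a(t))$ and $\rho_t(m_a)=\exp(\mu_a(t)q_a(t))$, where $q_a(t)$ is axial and $\mu_a(0)=2\pi i$.

\begin{lem}\label{lem:link}
The numbers $\Lk_j(a,a)$ and $\Lk_j(a,b)^2$ lie in $K$. For every path $\rho_t$ as above,
$$\lambda_b'(0)=\sum_a\Lk_1(a,b)\,\mu_a'(0).$$
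\end{lem}

\begin{proof}
If $\gamma\in\Gamma$ generates the stabiliser of $q_a$, then $\gamma^2-\gamma^{-2}$ gives a $K$--rational field $p_a$ with $q_a=c_ap_a$. We have $c_a^2\in K$ since $B(q_a,q_a)=1$. The cycles $m_a\otimes p_a^j$ and $l_a\otimes p_a^j$ are $K$--rational, so $\Lk_j(a,b)\in(c_b/c_a)^jK$.

For the second claim, put $\kappa=\rho_0'\rho_0^{-1}$. Since $B(q_a'(0),q_a)=0$, this cocycle satisfies $B(\kappa(l_a),q_a)=\lambda_a'(0)$ and $B(\kappa(m_a),q_a)=\mu_a'(0)$. Now evaluate it on \eqref{eq:link}.
\end{proof}

\subsection{Cusps}\label{sec:cusps}

Suppose instead that $M$ has $n\ge1$ cusps. For each cusp $a$ choose a basis $m_a,l_a$ of the peripheral group and a coordinate $z$ in which these act as $z+1$ and $z+\tau_a$, where $\im\tau_a>0$. Let $q_a$ be the parabolic field $1$ in this coordinate. Let $\cO(a,b)$ be the set of oriented complete geodesics from cusp $a$ to cusp $b$. These again correspond to the orbits of the stabiliser of $q_b$ on $\Gamma q_a\setminus\{q_b\}$. In the coordinate of $b$, such a field is $c^2(X-z_0)^2$, and we define the complex length by $e^\delta=c^2$. Then $d=\re\delta$ is the signed distance between the horospheres on which the meridians have length one.

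Truncate $M$ along tori $\partial_aM$ at a large height $h_0$. Write $z=s+\tau_at$ with $s,t$ real, and consider the closed $V_j$--valued forms
$$A_a=e_z\,dz,\qquad D_a=1\cdot dt$$
on $\partial_aM$, which we orient by $ds\wedge dt$. Denote by $\cL_j$ the image of $H^1(M;V_j)$ in $\bigoplus_aH^1(\partial_aM;V_j)$.

Under the irreducible $N$--dimensional representation of $SL_2(\C)$ one has $\mathfrak{sl}_N(\C)=V_1\oplus\dots\oplus V_{N-1}$, and the $SL_N(\C)$--character variety of $M$ is smooth at the resulting character~\cite{MP2}. So $\cL_1\oplus\dots\oplus\cL_{N-1}$ is the restriction of its tangent space to the boundary. For $N=2$, let $u_a$ and $u_a\tau_a(u)$ be the log holonomies of $m_a$ and $l_a$. Then the $u_a^2$ are local coordinates at the complete structure, and the $\tau_a(u)$ are holomorphic functions of them with $\tau_a(0)=\tau_a$ (see \cite{NZ,MP2}).

\begin{lem}\label{lem:cusp}
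The classes of $A_a$ and $D_a$ form a $K$--rational basis of $H^1(\partial_aM;V_j)$, and $\cL_j$ is a $K$--rational subspace of dimension $n$. Moreover,
$$
\cL_1=\Big\{\sum_a x_aA_a+y_aD_a\ \Big|\ y_a=2\sum_b\frac{\partial\tau_a}{\partial(u_b^2)}(0)\,x_b\Big\}.
$$
\end{lem}

\begin{proof}
The groups $H^0$ and $H^2$ of the torus are one-dimensional, so $H^1$ is two-dimensional. The cup product on it is antisymmetric and $\int B(A_a\wedge D_a)=1$, so we have a basis. The $K$--form of $V_1$ contains the isotropic vector $1$, and hence a second isotropic vector $p$ with $B(1,p)=-2$. After translating $z$ we have $p=X^2$, and the bracket of these fields shows that $X$ is $K$--rational too. Since $\tau_a\in K$, the periods of $A_a$ and $D_a$ are $K$--rational. Poincar\'e duality gives $\dim\cL_j=n$.

Take a holomorphic path of representations through the complete structure. After conjugation, $m_a$ and $l_a$ map to $\exp(\xi)$ and $\exp(\tau_a(u)\xi)$, where $\xi=1-u_a^2X^2/4$; note that $B(\xi,\xi)=u_a^2$. The tangent cocycle takes the translation by $s+\tau_at$, for integers $s,t$, to
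$$\int_0^{s+\tau_at}\xi'(X-z)\,dz+t\,\tau_a',$$
where primes denote derivatives along the path. This is the period of $\frac12(u_a^2)'A_a+\tau_a'D_a$. These classes fill a subspace of dimension $n$, which is therefore $\cL_1$.
\end{proof}

\subsection{Equidistribution and counting}

We use two consequences of mixing, both valid in the settings of \S\ref{sec:links} and \S\ref{sec:cusps}. Conjugate $\Gamma$ so that $q_a=(1-X^2)/2$ or $q_a=1$. Let $H$ be the stabiliser of $q_a$ in $G$, and put $g_r(z)=e^{-r}z$.
\begin{itemize}
\item[(E)] If $f$ is continuous with compact support on $\Gamma\backslash G$, then the mean of $f(xg_r)$ over $x\in(\Gamma\cap H)\backslash H$ tends to the mean of $f$ as $r\to\infty$.
\item[(C)] The number of elements of $\cO(a,b)$ with $d\le T$ is asymptotic to $C\,v_av_b\,e^{2T}/\vol(M)$. Here $v_a=\re\lambda_a$ for links and $v_a=\im\tau_a$ for cusps, and $C>0$ is a universal constant in each case.
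\end{itemize}
Statement (E) is \cite[Theorem 1.2]{EM} in the axial case, applied in $SL_2(\C)$, and \cite[Proposition 2.2.1]{KM} in the parabolic case. Statement (C) is proved in \cite{PP}.

\section{Statements and proofs of the main results}

The main results are Theorems~\ref{thm:closed} and \ref{thm:cusped}. Both are obtained by averaging one closed form over an orbit $\Gamma q_a$ and applying Stokes' theorem.

\subsection{A closed form and its averages}

For an axial or parabolic field $q$, define the $V_j$--valued 1--form
$$
\omega_q=\pi_q^*\left(\frac{e_z\,dz}{q(z)^{j+1}}\right),\qquad\text{so that}\qquad
B(\omega_q,p)=\pi_q^*\left(\frac{p(z)\,dz}{q(z)^{j+1}}\right)
$$
for all $p\in V_j$. It is closed, being the pull-back of a holomorphic form. The last expression is independent of the coordinate, so $q\mapsto\omega_q$ is $G$--equivariant.

For a function $\psi$ on $\R$ we write $\psi_T(r)=\psi(r-T)$. We fix a smooth function $\chi$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$.

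\begin{lem}\label{lem:average}
Let $\psi$ be smooth with compact support. As $T\to\infty$, the forms
$$
\sum_{q\in\Gamma q_a}\psi_T(r_q)\,\omega_q\qquad\text{and}\qquad\sum_{q\in\Gamma q_a}\psi_T(r_q)\,dr_q\wedge\omega_q
$$
tend to zero uniformly on compact subsets of $M$.
\end{lem}

\begin{proof}
Let $o=(0,1)$. Give $W=\Lambda^*T_o^*\HH^3\otimes V_j$ a $PSU(2)$--invariant Hermitian product, and transport it to all other points by $G$. Normalise $q=q_a$ as in (E). Every point with $r_q=r>0$ is $xg_ro$ for a unique $x\in H$. The element $(xg_r)^{-1}$ carries $q$ to $(e^r-e^{-r}X^2)/2$ or to $e^r$. It therefore carries the value of $\omega_q$ at this point to
\begin{equation}\label{eq:value}
\sigma_r=(2e^{-r})^j\,e_0\left(\frac{d\re w}{\cosh r}+i\,\frac{d\im w}{\sinh r}\right)
\qquad\text{or}\qquad
\sigma_r=e^{-(j+1)r}e_0\,dw
\end{equation}
respectively. The frame field $xg_r$ has bounded derivative for $r\ge1$, since its connection coefficients are $\tanh r$ and $\coth r$, or $1$. Hence $\omega_q$, $dr_q\wedge\omega_q$ and their first derivatives are $O(e^{-(j+1)r_q})$ there.

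The group $\Gamma\cap H$ acts cocompactly on the level sets of $r_q$. So the number of terms that are non-zero on a given compact subset of $\HH^3$ is bounded by the number of orbit points in a ball of radius $T+O(1)$, which is $O(e^{2T})$. This proves the lemma for $j\ge2$.

For $j=1$ it shows that the sums are bounded and equicontinuous on compact sets, so it suffices to prove weak convergence. A continuous compactly supported $V_1$--valued form on $M$ corresponds to a $PSU(2)$--equivariant function $\zeta\colon\Gamma\backslash G\to W$. Its inner product with the first sum unfolds to
$$\int\psi_T(r)\,\operatorname{area}(r)\,\langle\sigma_r,\zeta_r\rangle\,dr.$$
Here $\zeta_r$ is the mean of $\zeta(xg_r)$ over $(\Gamma\cap H)\backslash H$, and $\operatorname{area}(r)$, the area of the level torus, is asymptotic to a multiple of $e^{2r}$. By \eqref{eq:value}, $\operatorname{area}(r)\,\sigma_r$ converges to a multiple of $e_0\,dw$. By (E), $\zeta_r$ converges to the mean of $\zeta$, which is fixed by $PSU(2)$. But the rotation $w\mapsto e^{i\theta}w$ multiplies $e_0\,dw$ by $e^{-2i\theta}$. So the two limits are orthogonal, and the integral tends to zero. This rotation fixes $dr_q$, so the same argument applies to the second sum.
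\end{proof}

\subsection{Periods}

For $u\in\C\setminus[-1,1]$, the Legendre functions of the second kind are given by
$$
Q_0(u)=\tfrac12\log\frac{u+1}{u-1},\qquad Q_1=uQ_0-1,\qquad (j+1)Q_{j+1}=(2j+1)uQ_j-jQ_{j-1},
$$
with the principal branch of the logarithm.

\begin{lem}\label{lem:axial}
Let $q$ and $p$ be axial fields whose axes are at complex distance $\delta$, where $d=\re\delta>0$. Let $\nu$ be the complex measure on $\R$ obtained by restricting $B(\omega_q,p^j)$ to the axis of $p$ and pushing forward by $r_q$. Then $\nu$ is finite and
$$\nu(\R)=2Q_j(\cosh\delta).$$
As $d\to\infty$, the total variation of $\nu$ is $O(e^{-(j+1)d})$, and
$$
\int\varphi\,d\nu=2e^{-(j+1)\delta}\left(\int_{-1}^1\varphi\big(d-\tfrac12\log(1-x^2)\big)(1-x^2)^j\,dx+O(\|\varphi\|e^{-d})\right),
$$
where $\|\varphi\|=\sup|\varphi|+\sup|\varphi'|$.
\end{lem}

\begin{proof}
First normalise so that $q=X$ and the axis of $p$ runs from $e^{-\eta}$ to $e^{\eta}$, with $|\im\eta|<\pi/2$. Then $u=B(q,p)=\coth\eta$. The image of this axis under $\pi_q$ is a path of finite length in $\C\setminus\{0\}$, so $\nu$ is finite. Its argument varies as along the straight segment from $e^{-\eta}$ to $e^\eta$. Substituting $z=e^y$ gives
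$$
\nu(\R)=I_j:=\int_{-\eta}^{\eta}f(y)^j\,dy,\qquad f(y)=\frac{p(z)}{z}=\frac{\cosh\eta-\cosh y}{\sinh\eta}.
$$
We have $f''=f-u$ and $(f')^2=f^2-2uf+1$, and therefore
$$(f^jf')'=(j+1)f^{j+1}-(2j+1)uf^j+jf^{j-1}.$$
As $f(\pm\eta)=0$, the $I_j$ satisfy the Legendre recurrence. Since $I_0=2\eta=2Q_0(u)$ and $I_1=uI_0-2$, we get $I_j=2Q_j(u)$.

For the estimates, normalise instead so that $p=(1-X^2)/2$ and $q$ is the image of $p$ under $z\mapsto e^\delta z$. By \eqref{eq:models} and a M\"obius change of coordinates, $\pi_p$ and $he^{r_p}$ extend smoothly to a neighbourhood of the origin in the closed half-space. They satisfy $\pi_p(w,0)=w$ and $\pi_p(0,h)=0$, and $he^{r_p}=1$ at the origin. Rescaling shows that on the axis of $p$,
$$\pi_q=w+O(e^{-d}),\qquad r_q=d-\log h+O(e^{-d}),$$
the first estimate holding together with its Euclidean first derivatives. Since $q=(e^\delta-e^{-\delta}X^2)/2$, on this axis we have
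$$B(\omega_q,p^j)=2e^{-(j+1)\delta}\big((1-w^2)^j\,dw+O(e^{-d})\big),$$
where the error is measured against Euclidean arc length. Both estimates follow, as $w$ is real and $h^2=1-w^2$ there.
\end{proof}

\begin{lem}\label{lem:parabolic}
In the coordinate of cusp $b$, let $q=e^\delta(X-z_0)^2$. Restrict $B(\omega_q\wedge A_b)$ to the plane $h=h_0$ and push it forward by $r_q$. The resulting measure $\nu$ satisfies
$$
\int\varphi\,d\nu=-\beta_j\,e^{-(j+1)\delta}\int_0^\infty\varphi(d+\log h_0+y)\,(2j+1)e^{-(2j+1)y}\,dy,
\qquad
\beta_j=(-1)^j\,2\pi i\,\frac{(j!)^2}{(2j+1)!}.
$$
The measure obtained in the same way from $B(\omega_q\wedge D_b)$ is zero.
\end{lem}

\begin{proof}
We may assume $z_0=0$. On the plane, $\pi_q=w+h_0^2/\bar w$ and $r_q=d+\log h_0+y$, where $e^y=1+|w|^2/h_0^2$. Since $B(e_z,e_w)=(-1)^j\binom{2j}{j}^{-1}(z-w)^{2j}$, we obtain
$$
B(\omega_q\wedge A_b)=(-1)^{j+1}\binom{2j}{j}^{-1}e^{-(j+1)\delta}\,\frac{h_0^{4j+2}}{(|w|^2+h_0^2)^{2j+2}}\;d\bar w\wedge dw.
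$$
Integration over the circles $|w|=\mathrm{const}$ turns $d\bar w\wedge dw$ into $2\pi i\,h_0^2e^y\,dy$, which gives the formula. Likewise,
$$
B(\omega_q,1)=e^{-(j+1)\delta}\,\frac{\bar w^{2j+2}\,dw-h_0^2\,\bar w^{2j}\,d\bar w}{(|w|^2+h_0^2)^{2j+2}},
$$
and both coefficients have mean zero on each of these circles.
\end{proof}

\subsection{Summation by length}

Lemmas~\ref{lem:axial} and \ref{lem:parabolic} attach a measure $\nu$ to each element of $\cO(a,b)$, taking $p=q_b$ in the first. Let $\varphi$ be smooth and zero near $+\infty$, and put $\Phi=\sum\varphi(r_q)\omega_q$, summed over $\Gamma q_a\setminus\{q_b\}$. This sum is locally finite, and unfolding gives
\begin{equation}\label{eq:unfold}
\sum_{\cO(a,b)}\int\varphi\,d\nu=\int_{\alpha_b}B(\Phi,q_b^j)
\qquad\text{or}\qquad
\sum_{\cO(a,b)}\int\varphi\,d\nu=\int_{\partial_bM}B(\Phi\wedge A_b)
\end{equation}
for links and cusps respectively. The next lemma replaces the smooth cutoff by a sharp one.

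\begin{lem}\label{lem:sum}
As $T\to\infty$,
$$\sum_{\cO(a,b)}\int\chi_T\,d\nu\;-\sum_{\cO(a,b),\ d\le T}\nu(\R)\ \longrightarrow\ 0.$$
If $j\ge2$, then $\sum\nu(\R)$ converges absolutely.
\end{lem}

\begin{proof}
By (C), the series $\sum e^{-3d}$ converges. So for $j\ge2$ the total variations are summable, and dominated convergence applies.

Let $j=1$. In both settings,
\begin{equation}\label{eq:model}
\int\varphi\,d\nu=\kappa\,e^{-2\delta}\,\widetilde\varphi(d)+O(\|\varphi\|e^{-3d}),
\qquad\text{where}\qquad
\widetilde\varphi(x)=\int\varphi(x+y)\,k(y)\,dy,
\end{equation}
for a constant $\kappa\neq0$ and a probability density $k$ that vanishes near $-\infty$ and decays exponentially at $+\infty$. The Fourier transform of $k$ is
$$\frac34\int_{-1}^1(1-x^2)^{1+i\xi/2}\,dx\qquad\text{or}\qquad\frac{3h_0^{-i\xi}}{3+i\xi}.$$
The first is a value of the beta function, and neither vanishes for real $\xi$.

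Let $N_T$ be the complex measure with an atom of mass $e^{-2\delta}$ at $d-T$ for each element of $\cO(a,b)$. By (C), the variations $|N_T|$ are uniformly bounded on unit intervals and converge vaguely to a multiple of Lebesgue measure.

Let $\psi$ be smooth with compact support. By \eqref{eq:unfold} and Lemma~\ref{lem:average}, $\sum\int\psi_T\,d\nu\to0$. The errors in \eqref{eq:model} for $\varphi=\psi_T$ are dominated by a convergent series. Each of them tends to zero as $T\to\infty$, because the other two terms do. Hence $\int\widetilde\psi\,dN_T\to0$. As $\widetilde\psi$ decays exponentially, every vague limit $N$ of the $N_T$ satisfies $\int\widetilde\psi\,dN=0$ for all $\psi$, that is, $N*k=0$. The bounded functions $\psi*N$ are then annihilated by convolution with $k$, so they vanish by Wiener's Tauberian theorem. Thus $N_T\to0$ vaguely.

The function $F=\widetilde\chi-\one_{(-\infty,0]}$ is bounded, decays exponentially and is continuous except at $0$. The limit of $|N_T|$ has no atom there, so $\int F\,dN_T\to0$. Finally, \eqref{eq:model} applied to $\chi_T$ and to the constant function $1$ gives
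$$\int\chi_T\,d\nu-\one_{d\le T}\,\nu(\R)=\kappa\,e^{-2\delta}F(d-T)+O(e^{-3d}).$$
Each error again tends to zero as $T\to\infty$, and summing over $\cO(a,b)$ proves the lemma.
\end{proof}

\subsection{The identities}

From now on, a series over $\cO(a,b)$ denotes the limit of its partial sums over $d\le T$.

\begin{thm}\label{thm:closed}
Let $\alpha_1\cup\dots\cup\alpha_n$ be a geodesic link in a closed oriented hyperbolic 3--manifold. For all $a,b$ and all $j\ge1$, the series below converges, absolutely if $j\ge2$, and
$$\one_{a=b}\,\lambda_a+2\sum_{\cO(a,b)}Q_j(\cosh\delta)=2\pi i\,\Lk_j(a,b).$$
\end{thm}

\begin{proof}
For large $T$ put
\begin{equation}\label{eq:Omega}
\Omega_T=\sum_{q\in\Gamma q_a}\chi_T(r_q)\,\omega_q,\qquad\text{so that}\qquad d\Omega_T=\sum_{q\in\Gamma q_a}\chi_T'(r_q)\,dr_q\wedge\omega_q.
\end{equation}
The form $\Omega_T$ is smooth on $M\setminus\alpha_a$. Its differential extends smoothly to $M$ and tends to zero uniformly by Lemma~\ref{lem:average}.

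On the tube about $\alpha_b$ we have $\Omega_T=\one_{a=b}\,\omega_{q_b}+\Phi_T$, where $\Phi_T$ is smooth and $d\Phi_T=d\Omega_T$. In coordinates where $q_b=X$, we have $B(\omega_{q_b},q_b^j)=\pi_{q_b}^*(dz/z)$, and this form has periods $2\pi i$ on $m_b$ and $\lambda_b$ on $l_b$. Apply Stokes' theorem to $B(\Phi_T,q_b^j)$ on a meridian disc, and on an annulus between $l_b$ and $\alpha_b$. Together with \eqref{eq:unfold}, this gives
\begin{align*}
\int_{m_b}B(\Omega_T,q_b^j)&=2\pi i\,\one_{a=b}+o(1),\\
\int_{l_b}B(\Omega_T,q_b^j)&=\one_{a=b}\,\lambda_a+\sum_{\cO(a,b)}\int\chi_T\,d\nu+o(1).
\end{align*}
The two sides of \eqref{eq:link} differ by the boundary of a 2--chain in $M\setminus L$ with coefficients in $V_j$. This chain does not depend on $T$, so the integral of $d\Omega_T$ over it tends to zero. By the first line, applied to all meridians, the second line therefore converges to $2\pi i\Lk_j(a,b)$. Lemmas~\ref{lem:axial} and \ref{lem:sum} complete the proof.
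\end{proof}

\begin{thm}\label{thm:cusped}
Let $M$ be an oriented hyperbolic 3--manifold of finite volume with $n\ge1$ cusps. For all $a,b$ and all $j\ge1$, the series
$$S_j(a,b)=(-1)^j\,2\pi i\,\frac{(j!)^2}{(2j+1)!}\sum_{\cO(a,b)}e^{-(j+1)\delta}$$
converges, absolutely if $j\ge2$, and
$$\cL_j=\Big\{\sum_ax_aA_a+y_aD_a\ \Big|\ y=S_jx\Big\}.$$
In particular, $S_j(a,b)$ lies in the invariant trace field, and \eqref{eq:quartic} holds.
\end{thm}

\begin{proof}
Represent an element of $\cL_j$ by a closed form $\eta$ on the truncated manifold that restricts to $x_bA_b+y_bD_b$ on each $\partial_bM$. Define $\Omega_T$ by \eqref{eq:Omega}. The tori all carry the boundary orientation or all its opposite, so Stokes' theorem and Lemma~\ref{lem:average} give
$$\sum_b\int_{\partial_bM}B(\Omega_T\wedge\eta)=\pm\int B(d\Omega_T\wedge\eta)\longrightarrow0.$$
The term $\omega_{q_a}$ restricts to $A_a$ on $\partial_aM$ and contributes $y_a$. The others are evaluated by \eqref{eq:unfold} and Lemmas~\ref{lem:parabolic} and \ref{lem:sum}. We obtain
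\begin{equation}\label{eq:graph}
y_a=\lim_{T\to\infty}\ \sum_b x_b\,\beta_j\sum_{\cO(a,b),\ d\le T}e^{-(j+1)\delta}.
\end{equation}
For $j\ge2$ each series converges absolutely. For $j=1$, Lemma~\ref{lem:cusp} allows us to take for $x$ any standard basis vector, so each series converges by \eqref{eq:graph}. Hence $\cL_j$ is contained in the graph of $S_j$. Both have dimension $n$, so they are equal. The last two claims now follow from Lemma~\ref{lem:cusp}.
\end{proof}

\subsection{Recovering the orthospectrum}

To treat both settings at once, write $Z_j=\Lk_j$ for a link and $Z_j=S_j$ for a cusped manifold. Each of these matrices can be computed from the holonomy representation and the peripheral elements by linear algebra over a number field.

\begin{cor}\label{cor:recover}
Fix any $j_0\ge2$.
\begin{itemize}
\item[i)] The sequence $(Z_j(a,b))_{j\ge j_0}$ determines the complex lengths of $\cO(a,b)$, with multiplicities. Infinitely many of its terms are non-zero.
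\item[ii)] If a simple closed geodesic $\alpha_a$ in a closed manifold has tube radius $R$, then
$$\limsup_{j\to\infty}\big|2\pi i\Lk_j(a,a)-\lambda_a\big|^{1/j}=e^{-2R}.$$
\item[iii)] The sequence $(Z_j(a,a))_{j\ge j_0}$, together with $\tau_a$ in the cusped case, determines $\vol(M)$. It therefore determines $M$ up to finitely many possibilities.
\end{itemize}
\end{cor}

\begin{proof}
Put $u=\cosh\delta$ for links and $u=e^\delta$ for cusps. By (C),
$$
g(t)=\sum_{\cO(a,b)}\left(\frac1{u-t}-\frac1u-\frac t{u^2}\right)
$$
is meromorphic on $\C$. Its poles are the numbers $u$, and the residues are minus their multiplicities. For cusps, the Taylor coefficient of $t^j$ is $S_j(a,b)/\beta_j$ when $j\ge2$. For links, Neumann's formula $2Q_j(u)=\int_{-1}^1P_j(t)(u-t)^{-1}dt$, where $P_j$ is the Legendre polynomial, gives
$$\int_{-1}^1g(t)P_j(t)\,dt=2\pi i\Lk_j(a,b)-\one_{a=b}\,\lambda_a\qquad(j\ge2).$$
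The left-hand side tends to zero, so the sequence determines $\one_{a=b}\,\lambda_a$, and hence these moments. In both settings it determines $g$ up to a polynomial. As $g$ has poles, this proves i).

For $a=b$, the largest ellipse with foci $\pm1$ inside which $g$ is holomorphic is $\{\cosh(2R+i\theta)\}$. Its semi-axes have sum $e^{2R}$, so ii) is the classical formula for the decay of Legendre coefficients \cite[Theorem 9.1.1]{Sz}.

For iii), we know $v_a$ and the lengths of $\cO(a,a)$, so (C) gives the volume. By the theorem of J\o rgensen and Thurston~\cite{Th}, only finitely many hyperbolic 3--manifolds have a given finite volume.
\end{proof}

\subsection{Positively oriented triangulations}

That positive shapes force a sign on the derivative of the holonomies goes back to \cite{NZ} and \cite{Ch}. We include a short proof based on \cite{CLT}. Theorem~\ref{thm:closed} converts the sign into a condition on the link alone.

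\begin{cor}\label{cor:positive}
Let $L$ be a geodesic link in a closed oriented hyperbolic 3--manifold $M$. Suppose that the incomplete structure on $M\setminus L$ is given by a positively oriented solution of the gluing equations of an ideal triangulation. Then the real symmetric matrix
$$
R_{ab}=\one_{a=b}\re\lambda_a+\sum_{\cO(a,b)}\re\left(u\log\frac{u+1}{u-1}-2\right),\qquad u=\cosh\delta,
$$
is positive definite.
\end{cor}

\begin{proof}
Let $0\neq v\in\R^n$. By \cite[Corollary 10]{CLT}, applied to the meridians, there is a path of positively oriented solutions whose completions are cone-manifolds with cone angles $2\pi+tv_a$ along $L$. Let $x(t)$ be the vector of their dihedral angles, and let $F(x)$ be the sum of the volumes of the tetrahedra.

The angle sums in the tetrahedra and about the edges are constant, and the angular holonomies of the meridians are affine in $t$. So $x''(0)$ is a tangential angle structure with zero angular holonomy on every meridian. By \cite[Theorem 7]{CLT}, it is a linear combination of the leading--trailing deformations of the edges and the meridians. The derivative of $F$ along each of these is minus the real part of the corresponding log-curvature or log holonomy, which is zero. The Hessian of $F$ is negative definite on variations preserving the angle sum of each tetrahedron~\cite{FG}, and $x'(0)\ne0$. Hence $(F\circ x)''(0)<0$.

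Schl\"afli's formula~\cite{CHK} gives $(F\circ x)'(t)=-\frac12\sum_bv_b\re\lambda_b(t)$. Since $\mu_a'(0)=iv_a$, Lemma~\ref{lem:link} and Theorem~\ref{thm:closed} give
$$(F\circ x)''(0)=-\frac1{4\pi}\sum_{a,b}R_{ab}\,v_av_b,$$
and the claim follows.
\end{proof}

\section{The shortest geodesic of Vol3}

The manifold Vol3 is the filling of the census manifold $m007$ along the slope $3m+l$, where $m,l$ is the census basis, and the core of the filling is a shortest geodesic. In \cite[\S3]{FPS} it is described by shapes $(x,y,z)$ with $xz=y$, $x+z=2y$ and $y^2+y+1=0$. The gluing variety is a smooth curve there, with tangent vector $(2-x,\,x-z,\,z-2)$. The log holonomy of $m$ is $\log\frac{z-1}{(1-x)yz}$, and its derivative along this vector is
$$1+\Big(\frac1x+\frac1z\Big)-\Big(\frac1{x-1}+\frac1{z-1}\Big)=5.$$
It is shown in \cite{FPS} that the derivative for $3m+5l$ vanishes. So the derivative for $l$ is $-3$, and that for the filling slope is $12$. As one of $\pm m$ is a longitude of the core, Lemma~\ref{lem:link} gives $\Lk_1=\pm5/12$, with the sign depending on orientations. Hence
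$$\lambda+2\sum Q_1(\cosh\delta)=\pm\frac{5\pi i}{6}.$$
In particular, the length of the shortest geodesic of Vol3 is exactly
$$\sum\re\left(2-u\log\frac{u+1}{u-1}\right),\qquad u=\cosh\delta,$$
summed over its oriented orthogeodesics. The matrix of Corollary~\ref{cor:positive} is therefore zero.

\section{The figure-eight knot and isolated cusps}

For the figure-eight knot, the log holonomies $u$ and $v=u\tau(u)$ of the meridian and longitude satisfy $\cosh(v/2)=1+\cosh u-\cosh2u$. This gives $\tau(u)=2\sqrt3\,i\,(1+u^2/3+\cdots)$. Normalise the knot group so that the meridian is $z+1$, and let $c$ run over the lower left entries of the non-trivial double cosets of the peripheral subgroup. Then \eqref{eq:quartic} reads
$$\lim_{T\to\infty}\ \sum_{|c|\le T}\frac1{c^4}=-\frac{4\sqrt3}{\pi}=-2.205\ldots.$$
The four terms with $|c|=1$ contribute $-2$.

Now let $M$ have two cusps that are strongly geometrically isolated in the sense of Neumann and Reid~\cite{NR}, as in \cite[\S4]{CLT}. Then $\tau_2$ does not depend on $u_1$, so the series $\sum e^{-2\delta}$ over the geodesics joining the two cusps is zero. On the other hand, $S_j(1,2)\neq0$ for infinitely many $j$ by Corollary~\ref{cor:recover}. So the isolation fails, already to first order, for $SL_N(\C)$ with $N$ large.

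The long Dehn fillings of the first cusp give infinitely many one-cusped manifolds with the same function $\tau(u)$. By Corollary~\ref{cor:recover}, only finitely many of them can share the sequence of subspaces $\cL_2,\cL_3,\dots$.

\end{document}
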